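\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{Hidden symmetries and smooth classification of non-invertible higher rank Anosov actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth actions of $\Z_+^k$ by covering maps of an arbitrary closed manifold which contain one transitive Anosov map. If such an action has no measurable rank one factors and no invertible factors, we prove that it is $C^\infty$ conjugate to an affine action on an infra-nilmanifold. This establishes the totally non-invertible case of the Katok--Spatzier conjecture for semigroups. If invertible factors are allowed, the action is a smooth extension of an action by orbifold diffeomorphisms, with infra-nilmanifolds as fibers. We construct the nilpotent group from the deck groups of the iterated coverings. The construction rests on a theorem that invariant sections over the solenoid of a higher rank action do not depend on the past.
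\end{abstract}

\maketitle

\section{Introduction}

\subsection{Smooth classification of higher rank Anosov semigroup actions}
Let $N$ be a simply connected nilpotent Lie group. An \emph{affine map} of $N$ is an automorphism followed by a translation. An \emph{infra-nilmanifold} is a quotient $\Pi\backslash N$, where $\Pi$ is a freely acting group of affine maps in which a lattice of left translations has finite index. A map between infra-nilmanifolds is affine if it has an affine lift.

Let $M$ be a closed connected manifold. A local diffeomorphism $f$ of $M$ is an \emph{Anosov map} if along every full orbit $(x_n)_{n\in\Z}$ the tangent spaces split invariantly as $E^s\oplus E^u$, with uniform exponential contraction on $E^s$ and uniform exponential expansion on $E^u$ \cite{MP,Prz}. Anosov diffeomorphisms and expanding maps are the two extreme cases. Expanding maps are topologically conjugate to affine maps, by the work of Shub and Gromov \cite{Shub,Gro}. For general Anosov maps even the underlying manifolds have not been classified.

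Katok and Spatzier conjectured that higher rank forces an algebraic structure: an abelian Anosov action without rank one factors should be smoothly conjugate to an affine action. Spatzier and Yang \cite{SY} proved the semigroup version of this statement for actions containing an expanding map, where the theorem of Gromov and Shub supplies the nilpotent group. We treat semigroup actions containing an arbitrary transitive Anosov map. Here the nilpotent group has to be built from the dynamics.

Let $\rho$ be an action of $\Z_+^k$ on $M$ by $C^\infty$ local diffeomorphisms, and put $g=\rho(1,\dots,1)$. The \emph{solenoid}
$$\s=\{(x_0,x_{-1},x_{-2},\dots): g(x_{-n-1})=x_{-n}\}$$
carries an action of $\Z^k$ covering $\rho$. Every $\rho$-invariant probability measure on $M$ has a unique invariant lift to $\s$. We call $\rho$ a \emph{transitive Anosov action} if some element $f=\rho(a_0)$ is a topologically transitive Anosov map. In that case $f$ has a unique measure of maximal entropy $\mu$, and $\mu$ is $\rho$-invariant.

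\begin{definition}\label{def:factors}
A transitive Anosov action $\rho$ has \emph{no rank one factors} if every subgroup of $\Z^k$ of rank $k-1$ acts ergodically on $\s$ with respect to the lift of $\mu$. An \emph{invertible factor} of $\rho$ is a continuous factor, on a compact Hausdorff space with more than one point, on which $\Z^k_+$ acts by homeomorphisms.
\end{definition}

The first condition says that there is no nontrivial measurable factor on which $\Z^k$ acts through a virtually cyclic group. It holds if there is a subgroup $\Z^2\subset \Z^k$ whose nonzero elements are all ergodic, which is the usual form of the higher rank hypothesis for affine actions. Invertible factors are absent if some element is \emph{topologically exact}, that is, if every nonempty open set is mapped onto $M$ by one of its iterates.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\rho$ be a transitive Anosov action of $\Z_+^k$ on a closed connected manifold $M$. If $\rho$ has no rank one factors and no invertible factors, then $\rho$ is $C^\infty$ conjugate to an affine action on an infra-nilmanifold.
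\end{theorem}

Only one element is assumed to be hyperbolic. There is no assumption on the topology of $M$, on the Lyapunov exponents, or on the existence of an invariant volume. We deduce the theorem from a structure theorem which allows invertible factors. Write $\pi:\tM\to M$ for the universal cover and $\Gamma$ for its deck group.

\begin{theorem}\label{thm:structure}
Let $\rho$ be a transitive Anosov action of $\Z_+^k$ on a closed connected manifold $M$. Assume that either
\begin{enumerate}
\item[(a)] $\rho$ has no rank one factors, or
\item[(b)] the transitive Anosov element $f$ is a diffeomorphism.
\end{enumerate}
Then a simply connected nilpotent Lie group $N$ acts smoothly, freely and properly on $\tM$, with the following properties.
\begin{enumerate}
\item Every lift of every $\rho(a)$ normalizes $N$, and $\Gamma\cap N$ is a lattice in $N$.
\item The $N$-orbits project to a $C^\infty$ foliation of $M$ by infra-nilmanifolds, and $\rho$ takes leaves to leaves by affine maps.
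\item The leaf space $Q$ is a closed orbifold on which $\rho$ induces an action by diffeomorphisms. Every invertible factor of $\rho$ is a factor of $Q$.
\end{enumerate}
The group $N$ is trivial if and only if all the maps $\rho(a)$ are diffeomorphisms.
\end{theorem}

Thus a single non-invertible element makes an irreducible action algebraic.

\begin{corollary}\label{cor:irreducible}
Let $\rho$ be as in Theorem \ref{thm:structure}, and suppose that some $\rho(a)$ is not injective. If $\rho$ preserves no smooth foliation with compact leaves of positive dimension and positive codimension, then $\rho$ is $C^\infty$ conjugate to an affine action on an infra-nilmanifold.
\end{corollary}

Case (b) gives a criterion in which neither ergodicity nor transitivity is assumed.

\begin{corollary}\label{cor:exact}
Suppose that a $C^\infty$ Anosov diffeomorphism of a closed connected manifold commutes with a topologically exact $C^\infty$ local diffeomorphism. Then one $C^\infty$ diffeomorphism conjugates both maps to affine maps of an infra-nilmanifold.
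\end{corollary}

Our method says nothing about the action on $Q$. In particular it does not settle the Katok--Spatzier conjecture for actions by diffeomorphisms, which remains open (see \cite{DZ}).

\subsection{Related results}
For $\Z^k$-actions on nilmanifolds, global rigidity was proved by Fisher, Kalinin and Spatzier \cite{FKS} when every Weyl chamber contains an Anosov element. Rodriguez Hertz and Wang \cite{RHW} showed that one Anosov element suffices. Spatzier and Yang \cite{SY} carried these methods over to expanding maps by proving exponential mixing on solenoids. Their topological higher rank hypothesis implies that of Definition \ref{def:factors}, by \cite[\S 3.2]{SY}, and expanding maps are topologically exact. So Theorem \ref{thm:main} extends their classification. It also covers actions with no expanding and no invertible element other than the identity, such as multiplication by $2+\sqrt2$ and $4+3\sqrt2$ on $\R^2/\Z[\sqrt2]$.

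On arbitrary manifolds, the known results for abelian actions require many Anosov elements. They also require the coarse Lyapunov distributions to be one-dimensional, or to satisfy conformality or pinching conditions. See the work of Kalinin and Spatzier \cite{KSp}, Kalinin and Sadovskaya \cite{KSa06}, Damjanovi\'c and Xu \cite{DX}, Spatzier and Vinhage \cite{SV}, and Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX}. For lattices in higher rank simple groups, where cocycle superrigidity is available, Lee and Maldonado \cite{LM} have recently classified volume preserving Anosov actions on arbitrary manifolds.

The idea of obtaining a Lie group as the closure of a group of symmetries of finite covers appears in the work of Farb and Weinberger on hidden symmetries of Riemannian manifolds \cite{FW}. Closest to our construction is a theorem of van Limbeek \cite{vL}. He obtains torus bundles from the deck groups of a self-covering with regular iterates, under a properness hypothesis on the group they generate. Our coverings need not be regular, and the corresponding compactness property is one of the main things we prove.

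\subsection{Invariant sections over solenoids}
For a single non-invertible map, unstable spaces and Oseledets splittings usually depend on the whole past of a point. Higher rank enters our proof through the following result, which rules this out and involves no hyperbolicity. Let $d$ be the number of sheets of $g$. Call a measure $\mu$ \emph{balanced} if $\mu(gB)=d\cdot\mu(B)$ for all Borel sets $B$ on which $g$ is injective.

\begin{theorem}\label{thm:descent}
Let $\rho$ be an action of $\Z^k_+$ by covering maps of $M$ which has a finite orbit. Let $\mu$ be an invariant probability measure for which every subgroup of rank $k-1$ is ergodic on $\s$. Let $E\to M$ be a continuous vector bundle to which $\rho$ lifts by fiberwise linear isomorphisms, and let $v$ be a $\Z^k$-invariant section of the pullback of $E$ to $\s$. Assume that either
\begin{enumerate}
\item[(i)] $v$ is continuous and $\mu$ has full support, or
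\item[(ii)] $v$ is measurable and $\mu$ is balanced.
\end{enumerate}
Then $v(x)$ depends only on $x_0$, up to a null set in case \textup{(ii)}.
\end{theorem}

As in the measure rigidity arguments of Rudolph \cite{Rud} and of Katok and Spatzier \cite{KS96}, we use elements which act isometrically on a part of the totally disconnected fiber of $\s$. Since no $p$-adic model is available, we locate these parts with Willis' theory of commuting automorphisms of totally disconnected groups \cite{Wil}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} describes the solenoid and outlines the argument. Theorem \ref{thm:descent} is proved in \S\ref{sec:descent}. In \S\ref{sec:poly} we construct finite dimensional spaces of functions on stable and unstable leaves. We use them in \S\ref{sec:closure} to produce a Lie group of homeomorphisms of $\tM$, whose structure is determined in \S\ref{sec:nil}. In \S\ref{sec:reg} we show that this group acts smoothly and prove the remaining results stated above.

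\begin{notation}
We write $A\ll B$ if $A\le CB$ for a constant $C$ independent of the base point and of the number of iterates. For a foliation $W$, the closed ball of radius $R$ about $z$ in the leaf $W(z)$ is denoted by $W_R(z)$. Smooth means $C^\infty$.
\end{notation}

\section{Preliminaries on Anosov maps and solenoids}\label{sec:prelim}

\subsection{The measure of maximal entropy}\label{ss:mme}
Let $f$ be a transitive Anosov map and $\widehat M$ its space of full orbits. Choose an embedding $i:M\to\R^p$ and a small $\epsilon>0$. The shift on $\widehat M$ is conjugate to the hyperbolic attractor of the map $(x,y)\mapsto(f(x),\epsilon y+i(x))$, which embeds the product of $M$ with a large ball into itself. Hence the theory of basic sets \cite{Bow} applies. The splitting $E^s\oplus E^u$ is continuous on $\widehat M$, and the shift is expansive. It is mixing because $\widehat M$ is connected.

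It follows that all powers of $f$ are transitive and have the same unique measure of maximal entropy $\mu$, which is mixing and has full support. A covering map commuting with $f$ is finite-to-one, so it takes $\mu$ to an $f$-invariant measure of the same entropy. It therefore preserves $\mu$.

\subsection{Standing assumption}
From now on $\rho$ is as in Theorem \ref{thm:structure}. The exceptions are \S\ref{ss:solenoid}, \S\ref{ss:one} and \S\ref{ss:descent}, where no Anosov element is needed.

For some $n$ the fixed points of $f^n$ form a nonempty finite invariant set. Given any such set, choose $q$ so that the $q$-th powers of the generators are idempotent on it. These powers then have a common fixed point. Replacing $\rho$ by $a\mapsto\rho(qa)$ changes neither the solenoid nor our hypotheses. So \emph{we assume that $\rho$ has a fixed point}. We return to the original action in \S\ref{ss:end}.

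Choose $o\in\tM$ over the fixed point. The lifts which fix $o$ generate an action $\tilde\rho$ of $\Z^k$ by diffeomorphisms of $\tM$. Let $F$ and $G$ be these lifts of $f$ and $g$, and put
$$\Gamma_n=G^{-n}\Gamma G^n,\qquad \Gamma_\infty=\bigcup_{n\ge0}\Gamma_n .$$
Then $\Gamma_n$ is the deck group of $g^n\circ\pi$, and it has index $d$ in $\Gamma_{n+1}$. Conjugation by a lift of $\rho(a)$, $a\in\Z^k_+$, maps each $\Gamma_n$ into itself. Since $G$ normalizes $\Gamma_\infty$, so does every $\tilde\rho(a)$.

\subsection{The solenoid as a quotient of a principal bundle}\label{ss:solenoid}
Let $U$ be the profinite completion of $\Gamma$. For $a\in\Z_+^k$, conjugation by $\tilde\rho(a)$ maps $\Gamma$ isomorphically onto a subgroup of finite index. It therefore extends to an isomorphism $u\mapsto a(u)$ of $U$ onto an open subgroup. We write $g(u)$ when $a=(1,\dots,1)$. The direct limit $\mathbf U=\bigcup_n g^{-n}(U)$ is a totally disconnected locally compact group on which $\Z^k$ acts by automorphisms. The compact subgroup $U_0=\bigcap_n g^n(U)$ is $\Z^k$-invariant.

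Consider the principal right $U$-bundle
$$X=\Gamma\backslash(\tM\times U)\longrightarrow M,\qquad x=[z,u]\longmapsto x_0=\pi(z).$$
For $a\in\Z^k_+$ the map $a[z,u]=[\tilde\rho(a)z,a(u)]$ is a homeomorphism of $X$, because $\Gamma/a(\Gamma)\to U/a(U)$ is a bijection. So $\Z^k$ acts on $X$, and
\begin{equation}\label{eq:twist}
b(xu)=(bx)\,b(u)\qquad\text{whenever } b\in\Z^k \text{ and } u,\,b(u)\in U .
\end{equation}
The map $x\mapsto((g^{-n}x)_0)_{n\ge0}$ identifies $X/U_0$ with $\s$. We regard functions on $\s$ as $U_0$-invariant functions on $X$, and give $X$ the $U_0$-invariant lift of the measure on $\s$. If $\mu$ is balanced, this measure is locally the product of $\mu$ with Haar measure, and so it is $U$-invariant.

\subsection{Outline of the proof}
For $\times2,\times3$ on the circle, $\Gamma_\infty$ is the group $\Z[1/6]$ of translations of $\R$, and its closure is the group we are looking for. In general we let $H$ be the closure of $\Gamma_\infty$ among homeomorphisms of $\tM$, and we let $N$ be the identity component of $H$.

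Almost every stable or unstable leaf in $X$ carries a finite dimensional space of ``polynomial'' functions. By Theorem \ref{thm:descent} these spaces descend to $\tM$, where $\Gamma_\infty$ permutes them. An element of $\Gamma_\infty$ is then controlled by a single matrix. This makes $H$ locally compact, and an averaging argument shows that it is a Lie group.

Theorem \ref{thm:descent} also implies that the matrices attached to $\Gamma_n$ typically have size $e^{o(n)}$. Since $\Gamma_n$ contains $d^n$ cosets of $\Gamma$, the pigeonhole principle gives many elements near the identity, and we obtain $H=\Gamma N$. The group $N$ is nilpotent because it is approximated by discrete subgroups. At this stage its elements are only known to be smooth on almost every leaf. A contraction estimate for high derivatives removes the exceptional set.

\section{Invariant sections for the extended $\Z^k$-action}\label{sec:descent}

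\subsection{One ergodic subgroup}\label{ss:one}
Let $E$ and $v$ be as in Theorem \ref{thm:descent}, and let $\mu$ be an invariant measure satisfying (i) or (ii). Put
$$U_v=\{u\in U: v(xu)=v(x)\text{ for almost every }x\in X\}.$$
In case (i) the identity then holds for all $x$. In both cases $U_v$ is a subgroup of $U$. The points $x$ and $xu$ lie over the same point of $M$, so \eqref{eq:twist} and the invariance of $v$ give
\begin{equation}\label{eq:back}
u\in U\ \text{ and }\ g^n(u)\in U_v\quad\Longrightarrow\quad u\in U_v .
\end{equation}

\begin{proposition}\label{prop:one}
If a subgroup $Z\subset\Z^k$ is ergodic on $\s$, then $U_v$ contains $Y=\bigcap_{b\in Z}b(U)$.
\end{proposition}

\begin{proof}
The compact groups $Y_j=g^j(Y)$ are $Z$-invariant and decrease to $U_0$. For $b\in Z$, write $b$ as a difference of elements of $\Z^k_+$. This shows that the linear map $E_{x_0}\to E_{(bx)_0}$ induced by $b$ depends only on $x_0$ and $(bx)_0$. By \eqref{eq:twist} it is constant along $Y$-orbits.

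Let $\nu_x$ be the image of Haar measure on $Y$ under $u\mapsto v(xu)\in E_{x_0}$, and let $E'_x$ be the linear span of its support. The family $\nu_x$ is $Z$-equivariant and constant along $Y$-orbits. We first construct inner products on the spaces $E'_x$ with the same two properties.

In case (i), let $O$ be the open set where $\dim E'_x$ is maximal. It is invariant under $Y$ and $Z$, so it has full measure and is dense. On $O$ we take the inner product dual to the form $\xi\mapsto\int\xi^2\,d\nu_x$ on $(E'_x)^*$. It is continuous on $O$.

In case (ii), consider $\theta_x(\xi)=\int\min(1,|\xi|)\,d\nu_x$ for $\xi\in(E'_x)^*$. This function is continuous, even, positive away from $0$ and nondecreasing along rays. Thus $\{\theta_x\le t\}$ is a compact neighborhood of $0$ for small $t>0$. The supremum of such $t$ is $Z$-invariant, so one value of $t$ works for almost every $x$. The ellipsoid of least volume containing $\{\theta_x\le t\}$ defines an inner product on $(E'_x)^*$, and hence on $E'_x$. Now $|v|$ is $Z$-invariant and therefore constant.

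In both cases we can define $Z$-invariant sections of $E'$ by
$$v_j(x)=\int_{Y_j}v(xu)\,du,\qquad w_j=v_j-v_{j-1}.$$
The functions $\langle w_i,w_j\rangle$ are invariant under $U_0$ and $Z$. So they are constant almost everywhere, and in case (i) they are constant on $O$. If $i<j$, then $w_i$ is $Y_{j-1}$-invariant while $w_j$ has mean zero on $Y_{j-1}$-orbits, so the constant is zero.

Thus the $w_j$ have constant lengths and are \emph{pointwise} orthogonal. At most $\operatorname{rank}E$ of them are nonzero. But $v_j\to v$, uniformly in case (i) and by martingale convergence in case (ii). Hence $v=v_j$ for some $j$. This means that $g^j(Y)\subset U_v$, and \eqref{eq:back} gives $Y\subset U_v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:descent}}\label{ss:descent}
We use the following result.

\begin{theorem}[Willis {\cite[\S\S 5--6]{Wil}}]
Let $\Z^k$ act by automorphisms on a totally disconnected locally compact group. Then there is a compact open subgroup which is a product $V=V_0V_1\cdots V_p$ of closed subgroups, where each $V_j$ is invariant under the kernel of some homomorphism $\Z^k\to\Z$.
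\end{theorem}

Apply this to $\mathbf U$. After applying a power of $g$ we may assume that $V\subset U$. If $Z_j$ is the kernel attached to $V_j$, then $V_j\subset\bigcap_{b\in Z_j}b(U)$. The rank of $Z_j$ is at least $k-1$, so $V_j\subset U_v$ by Proposition \ref{prop:one}. Hence $U_v$ is open. It contains $U_0$, so by compactness it contains some $g^n(U)$. By \eqref{eq:back}, $U_v=U$. \qed

\subsection{The unstable foliation and the measure}
We return to the standing assumption. \emph{The conclusion of Theorem \ref{thm:descent} holds in case \textup{(b)} as well.} Indeed, in that case $a_0(U)=U$. Moreover $a_0$ is ergodic on $\s$, being an inverse limit of copies of $(M,\mu,f)$. So Proposition \ref{prop:one} applies with $Y=U$. We shall refer to Theorem \ref{thm:descent} in both cases.

The splitting $E^s\oplus E^u$ over $\s$ is characterized by growth under $f$, so it is $\Z^k$-invariant. Apply Theorem \ref{thm:descent}(i) to the projection onto $E^u$ along $E^s$. We find that the splitting is defined on $M$.

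Consequently $F$ is an Anosov diffeomorphism of $\tM$ with a $\Gamma$-invariant splitting. Let $W^s$ and $W^u$ be its stable and unstable foliations. Their leaves are smooth and vary continuously in the $C^\infty$ topology. Any curve tangent to $E^s$ or $E^u$ lies in a leaf, so both foliations are invariant under $\Gamma$ and $\tilde\rho$, and hence under $\Gamma_\infty$.

Let $m$ be the lift of $\mu$ to $\tM$. On $\tM$, ``almost every'' always refers to $m$.

\begin{proposition}\label{prop:measure}
The measure $\mu$ is balanced, and $m$ is $\Gamma_\infty$-invariant. If $B\subset\tM$ has full measure, then for almost every $z$ the set $B$ is dense in both $W^s(z)$ and $W^u(z)$ for the leaf topology.
\end{proposition}

\begin{proof}
Over a small product box $D^u\times D^s\subset M$, the space $\widehat M$ has the form $D^u\times D^s\times\Omega$, where $\Omega$ is the set of $f$-pasts of a point. The sets $D^u\times\{\mathrm{pt}\}$ lie in unstable sets, and the sets $\{\mathrm{pt}\}\times D^s\times\Omega$ lie in stable sets. By Ruelle and Sullivan \cite{RS}, the measure of maximal entropy is a product $m^u\times\nu$ there. Both factors have full support, $m^u$ is invariant under stable holonomy, and $\nu$ is invariant under unstable holonomy. By Bowen and Marcus \cite{BM}, the unstable lamination of a mixing basic set has only one holonomy invariant transverse measure up to scale.

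Let $m^s$ be the projection of $\nu$ to $D^s$. It is a holonomy invariant transverse measure for the unstable foliation of $M$. Path lifting preserves the uniform measure on $\Omega$. So the product of $m^s$ with the uniform measure is again a holonomy invariant transverse measure on $\widehat M$, and it equals $\nu$. In terms of pullbacks of measures by coverings, this gives $f^*\mu=d_f\mu$, where $d_f$ is the number of sheets of $f$.

The probability measure $\mu'=d^{-1}g^*\mu$ also satisfies $f^*\mu'=d_f\mu'$, so it is $f$-invariant. It has $\mu$ as a factor, so its entropy is maximal and $\mu'=\mu$. Thus $\mu$ is balanced. Then $G$ multiplies $m$ by a constant, and $\Gamma_\infty$ preserves $m$.

Finally, $m=m^u\times m^s$ in each box. So $B$ is dense in almost every plaque of either foliation. By holonomy invariance, the leaves which contain an exceptional plaque form a null set.
\end{proof}

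We fix a metric on $M$ adapted to $f$. We scale it so that leaf balls of radius $3$ lie in normal coordinate charts and the following holds for some $\delta_0\in(0,1)$ and $C_0\geq1$.
\begin{itemize}
\item If $\dist(a,b)\le\delta_0$, then $W^s_{1/2}(a)\cap W^u_{1/2}(b)$ is a single point $[a,b]$. It depends continuously on $(a,b)$, and its leaf distances to $a$ and $b$ are at most $C_0\,\dist(a,b)$.
\item A path in a leaf whose diameter in $\tM$ is at most $\delta_0$ stays in the leaf ball of radius $1/2$ about its initial point.
\end{itemize}

\section{Polynomial functions on stable and unstable leaves}\label{sec:poly}

\subsection{Construction over the solenoid}
The spaces below are a version of the non-stationary normal forms of Guysinsky and Katok \cite{GK}, in the measurable setting of \cite{KSa17,Mel}. We include the short proof of what we need.

Let $(W,T)$ denote either $(W^s,f)$ or $(W^u,f^{-1})$, with $T$ acting on $X$. For $x=[z,u]$, let $W(x)$ be the leaf $W(z)$, mapped into $X$ by $w\mapsto[w,u]$. Choose $\lambda<1$ and $\kappa>0$ such that $\|DT\|\le\lambda$ and $\|DT^{-1}\|\le e^\kappa$ along leaves.

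By induction on the order, each derivative of $T^n$ along leaves is $\ll\lambda^n$. So if a function $\psi$ has vanishing $r$-jet at $T^nx$, the chain rule and Taylor's formula give
\begin{equation}\label{eq:flat}
\|\psi\circ T^n\|_{C^l(W_R(x))}\ll\lambda^{(r+1)n}\|\psi\|_{C^l(W_R(T^nx))}\qquad(l>r).
\end{equation}

Let $P_x$ be the space of all $\varphi\in C^\infty(W(x))$ such that
$$\limsup_{n\to\infty}\frac1n\log\|\varphi\circ T^{-n}\|_{C^l(W_R(T^nx))}\le\kappa\qquad\text{for all }l\text{ and }R.$$
This space does not change when $x$ moves in its leaf, and the family $P_x$ is $\Z^k$-equivariant. Let $J^r$ be the bundle over $M$ of $r$-jets of functions along $W$, and put
$$S^r_x=\Big\{\xi\in J^r_{x_0}:\limsup_{n\to\infty}\frac1n\log|T^n_*\xi|\le\kappa\Big\}.$$

\begin{lemma}\label{lem:poly}
Let $r\ge1$ satisfy $e^\kappa\lambda^{r+1}<1$. For every $x$, taking the $r$-jet at $x$ is an isomorphism $P_x\to S^r_x$. For almost every $x$, the evaluation map $e_x:W(x)\to P_x^*$ is an immersion.
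\end{lemma}

\begin{proof}
Injectivity follows from \eqref{eq:flat} with $\psi=\varphi\circ T^{-n}$. Given $\xi\in S^r_x$, let $\varphi_n$ be the function on $W(T^nx)$ which in normal coordinates is the polynomial with jet $T_*^n\xi$ times a fixed cutoff. The function $\varphi_{n+1}\circ T-\varphi_n$ has vanishing $r$-jet, and its $C^l$ norm is $\ll|T^n_*\xi|$. By \eqref{eq:flat}, the functions $\varphi_n\circ T^n$ converge to a smooth function $\varphi$ with jet $\xi$, and
$$\|\varphi\circ T^{-n}\|_{C^l(W_R(T^nx))}\ll\sum_{i\ge0}\lambda^{(r+1)i}|T_*^{n+i}\xi| .$$
Thus $\varphi\in P_x$. The construction also shows that $P_x$ depends measurably on $x$.

For almost every $x$, the space $S^r_x$ is the sum of the Oseledets spaces of $T_*$ with exponents at most $\kappa$. A jet in the sum of the other Oseledets spaces decays under $T_*^{-n}$ faster than $e^{-\kappa n}$, so its differential vanishes. Hence the differentials of the elements of $P_x$ span the cotangent space of the leaf at $x$. So $e_x$ is an immersion on a ball about $x$. Poincar\'e recurrence and the contraction of leaves extend this to the whole leaf.
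\end{proof}

We fix such an $r$, and norm $P_x$ by the $r$-jet at $x$.

\subsection{Independence of the past}

\begin{proposition}\label{prop:poly}
For almost every $z\in\tM$, the space $P_{[z,u]}\subset C^\infty(W(z))$ is the same for almost all $u\in U$.
\end{proposition}

\begin{proof}
The Oseledets projection onto $S^{r+1}_x$ is a $\Z^k$-invariant section of $\mathrm{End}(J^{r+1})$ over $\s$. By Theorem \ref{thm:descent}(ii) it depends only on $x_0$. By Proposition \ref{prop:measure}, for almost every $(z,u,u')$ the spaces $P=P_{[z,u]}$ and $P'=P_{[z,u']}$ therefore have the same set of $(r+1)$-jets at a dense set of points of $W(z)$. The $r$-jet at any point is injective on both spaces. So their sets of $(r+1)$-jets form smooth subbundles, which agree everywhere.

Let $\varphi_i$ be a basis of $P$ and let $\varphi\in P'$. Then $j^{r+1}_w\varphi=\sum c_i(w)j^{r+1}_w\varphi_i$ with smooth coefficients $c_i$. Differentiating the corresponding identity for $r$-jets gives $\sum dc_i(w)\otimes j^r_w\varphi_i=0$. Hence the $c_i$ are constant, and $\varphi\in P$. By symmetry $P=P'$.
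\end{proof}

We denote the resulting spaces on $W^s(z)$ and $W^u(z)$ by $P^s_z$ and $P^u_z$. They are equivariant under $\Gamma$ and $G$. So they are equivariant under $\Gamma_\infty$ on an invariant set of full measure, to which we restrict attention. For $\gamma\in\Gamma_\infty$ and $\sigma\in\{s,u\}$, let
$$L^\sigma(\gamma,z):(P^\sigma_z)^*\to(P^\sigma_{\gamma z})^*$$
be the transpose of composition with $\gamma$. Then
\begin{equation}\label{eq:lin}
e^\sigma_{\gamma z}\circ\gamma=L^\sigma(\gamma,z)\circ e^\sigma_z\qquad\text{on }W^\sigma(z).
\end{equation}
Put $L=L^s\oplus L^u$. This is a cocycle over the action of $\Gamma_\infty$.

\begin{proposition}\label{prop:subexp}
For every $\epsilon>0$ there are sets $M_n\subset M$ with $\mu(M_n)\to1$ such that $\|L(\gamma,z)^{\pm1}\|\ll e^{\epsilon n}$ whenever $\gamma\in\Gamma_n$ and $\pi(z),\pi(\gamma z)\in M_n$.
\end{proposition}

\begin{proof}
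We treat the two foliations separately. Let $\chi_i$ be the Lyapunov exponents of $g_*$ on $J^r$ over $\s$. They are $\Z^k$-invariant, hence constant. The Oseledets projections $\Pi_i$ are $\Z^k$-invariant, so they are defined on $M$ by Theorem \ref{thm:descent}(ii). Let $M_n$ consist of the typical points $y$ such that, for all $i$,
$$\|\Pi_i(y)\|\le e^{\epsilon n/3},\qquad \big\|\big(g^n_*|_{\operatorname{im}\Pi_i(y)}\big)^{\pm1}\big\|\le e^{(\pm\chi_i+\epsilon/3)n}.$$
Then $\mu(M_n)\to1$.

If $y=\pi(z)$ and $y'=\pi(\gamma z)$, then $g^ny=g^ny'$, and $\gamma$ acts on jets by $g^n_*(y')^{-1}g^n_*(y)$. The splittings at $y$ and $y'$ have the same image at $g^ny$. So the factors $e^{\pm\chi_in}$ cancel on each summand, which gives the estimate.
\end{proof}

\section{The closure of the deck groups}\label{sec:closure}

Give $\mathrm{Homeo}(\tM)$ the compact-open topology, which makes it a Polish group. Let $H$ be the closure of $\Gamma_\infty$. Its elements preserve $m$, $W^s$ and $W^u$. In this section we prove that $H$ is a Lie group.

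\subsection{Control by two leaves}

\begin{lemma}\label{lem:rect}
Put $\delta_1=\delta_0/(40C_0)$ and let $\delta\le\delta_1$. Suppose that $\gamma\in H$ maps $W^\sigma_\delta(z)$ into $W^\sigma_{2\delta_1}(\gamma z)$ for $\sigma=s,u$. Then
$$\gamma[a,b]=[\gamma a,\gamma b]\qquad\text{for all }a\in W^u_\delta(z),\ b\in W^s_\delta(z).$$
The points $[a,b]$ cover the ball $B(z,\delta/C_0)$.
\end{lemma}

\begin{proof}
Let $t\in[0,1]$ be maximal such that the formula holds on $D_t=W^u_{t\delta}(z)\times W^s_{t\delta}(z)$. On $D_t$ the points $\gamma[a,b]$ lie within $\delta_0/4$ of $\gamma z$. Suppose that $t<1$. For some $t'>t$, the points $\gamma[a,b]$ with $(a,b)\in D_{t'}$ form a set of diameter less than $\delta_0$. Moving $b$ to $z$ gives a path in this set from $\gamma[a,b]$ to $\gamma a$ inside a stable leaf. So $\gamma[a,b]\in W^s_{1/2}(\gamma a)$, and likewise $\gamma[a,b]\in W^u_{1/2}(\gamma b)$. The formula therefore holds on $D_{t'}$, a contradiction.

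For the last statement, write $w=[[w,z],[z,w]]$.
\end{proof}

Call a compact set $K\subset\tM$ \emph{regular} if, for $z\in K$ and $\sigma=s,u$, the map $e^\sigma_z$ is an immersion and the restriction of $P^\sigma_z$ to $W^\sigma_2(z)$ depends continuously on $z$ in the $C^\infty$ topology. By Lusin's theorem, every bounded Borel set contains regular sets of almost full relative measure. Locally on $K$ we can choose continuous bases of $P^\sigma_z$, and we use them to write $L$ as a matrix.

\begin{lemma}\label{lem:control}
Let $K$ be regular, let $\gamma_j\in\Gamma_\infty$, and suppose that $z_j$ and $\gamma_jz_j$ lie in $K$.
\begin{enumerate}
\item Let $0<\delta\le1$. If the sets $\gamma_jW^\sigma_\delta(z_j)$ have diameter at most $\delta_0$, then $L^\sigma(\gamma_j,z_j)$ is bounded, and the restrictions of $\gamma_j$ to $W^\sigma_\delta(z_j)$ have bounded derivatives of every order.
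\item If $z_j$ and $\gamma_jz_j$ tend to the same point $z$ and $L(\gamma_j,z_j)\to\id$, then $\gamma_j\to\id$ uniformly on $B(z,\delta_2)$, where $\delta_2=\delta_1/(2C_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The images lie in $W^\sigma_{1/2}(\gamma_jz_j)$. So for $\varphi\in P^\sigma_{\gamma_jz_j}$ of norm one, $\varphi\circ\gamma_j$ is uniformly bounded on $W^\sigma_\delta(z_j)$. The supremum over $W^\sigma_\delta(z)$ is a norm on $P^\sigma_z$, and it is equivalent to the given norm uniformly for $z\in K$. This bounds $L^\sigma$. The right side of \eqref{eq:lin} now has bounded derivatives. Since the maps $e^\sigma_{\gamma_jz_j}$ lie in a compact family of immersions, the derivatives of $\gamma_j$ are bounded as well.

(2) Use normal coordinates to identify $W^\sigma_2(z_j)$ and $W^\sigma_2(\gamma_jz_j)$ with $W^\sigma_2(z)$. Both $e^\sigma_{z_j}$ and $e^\sigma_{\gamma_jz_j}$ converge to the immersion $e^\sigma_z$. There is a small $\tau>0$ such that $|e^\sigma_z(w')-e^\sigma_z(w)|\ge\tau\,\dist(w,w')$ when $w\in W^\sigma_1(z)$ and $\dist(w,w')\le\tau$.

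By \eqref{eq:lin}, there are $\epsilon_j\to0$ such that on $W^\sigma_1(z_j)$ the inequality $\dist(\gamma_jw,w)\le\tau$ implies $\dist(\gamma_jw,w)\le\epsilon_j$. The first inequality holds at the center. By connectedness the second holds everywhere for large $j$. Now apply Lemma \ref{lem:rect}.
\end{proof}

\subsection{Local compactness}

\begin{proposition}\label{prop:uc}
If $\gamma_j\in\Gamma_\infty$ tends to the identity uniformly on a nonempty open set, then $\gamma_j\to\id$ in $H$.
\end{proposition}

\begin{proof}
Suppose that $\gamma_j\to\id$ uniformly near $z$. Since $\tM$ is connected, it suffices to prove uniform convergence on $B(z,\delta_2/2)$. In doing so we may pass to subsequences.

Take a small ball $B'$ about $z$, and let $B''$ be the ball of twice the radius. Choose a regular set $K$ with $m(B''\setminus K)<m(B')/2$. For large $j$ we have $\gamma_jB'\subset B''$. Since $\gamma_j$ preserves $m$, there is $z_j\in B'\cap K$ with $\gamma_jz_j\in K$. We may assume that $z_j\to z'$, and then $\gamma_jz_j\to z'$.

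By Lemma \ref{lem:control}(1) the matrices $L^\sigma(\gamma_j,z_j)$ are bounded. By \eqref{eq:lin}, any limit of them fixes $e^\sigma_{z'}(w)$ for all $w$ near $z'$ in the leaf. These vectors span $(P^\sigma_{z'})^*$, so $L(\gamma_j,z_j)\to\id$. Lemma \ref{lem:control}(2) finishes the proof.
\end{proof}

\begin{proposition}\label{prop:lc}
The group $H$ is locally compact.
\end{proposition}

\begin{proof}
Let $\delta=\delta_0/4$. Consider a sequence $\gamma_j\in\Gamma_\infty$ such that $\gamma_j$ and $\gamma_j^{-1}$ move each point of the closed ball $\overline B(o,3\delta)$ by less than $\delta$. It suffices to find a convergent subsequence.

As in the preceding proof, there are a regular set $K$ and points $z_j\in K\cap B(o,\delta)$ with $\gamma_jz_j\in K$. We may assume that $z_j\to z$ and $\gamma_jz_j\to z'$. By Lemma \ref{lem:control}(1), the maps $\gamma_j$ are uniformly Lipschitz on $W^\sigma_\delta(z_j)$, and their inverses are uniformly Lipschitz on $W^\sigma_\delta(\gamma_jz_j)$. By Lemma \ref{lem:rect}, the $\gamma_j$ are equicontinuous near $z$ and the $\gamma_j^{-1}$ are equicontinuous near $z'$. Pass to a subsequence along which both converge uniformly there.

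As $i,j\to\infty$, we then have $\gamma_i^{-1}\gamma_j\to\id$ near $z$ and $\gamma_i\gamma_j^{-1}\to\id$ near $z'$. By Proposition \ref{prop:uc} both limits hold in $H$. A Polish group is complete in its two-sided uniformity, so $\gamma_j$ converges.
\end{proof}

\begin{lemma}\label{lem:ae}
Each $\gamma\in H$ restricts to a diffeomorphism $W^\sigma(z)\to W^\sigma(\gamma z)$ for almost every $z$. If $H'\subset H$ is a closed subgroup, then almost every $z$ has the following two properties.
\begin{enumerate}
\item Haar almost every element of $H'$ restricts to a diffeomorphism on $W^\sigma(z)$.
\item Every element of $H'$ which preserves $W^\sigma(z)$ restricts to a diffeomorphism of it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma_j\to\gamma$ with $\gamma_j\in\Gamma_\infty$, and let $B$ be a ball. There is $\delta>0$ such that $\gamma_jW^\sigma_\delta(z)$ has diameter at most $\delta_0$ for all $j$ and all $z\in B$. By invariance of $m$ and Fatou's lemma, for almost every $z\in B$ some regular set contains $z$ and infinitely many of the points $\gamma_jz$. Then $\gamma$ is smooth on $W^\sigma_\delta(z)$ by Lemma \ref{lem:control}(1). By Proposition \ref{prop:measure}, $\gamma$ is smooth on almost every leaf. The same applies to $\gamma^{-1}$.

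Property (1) follows by Fubini's theorem. If $\gamma\in H'$ preserves a leaf with this property, choose $h\in H'$ such that both $h$ and $h\gamma$ are diffeomorphisms on that leaf. Then so is $\gamma=h^{-1}(h\gamma)$.
\end{proof}

\subsection{Small compact subgroups}
The Hilbert--Smith conjecture, a proof of which was announced in \cite{OAI}, would now imply that $H$ is a Lie group. We give a direct argument instead, by adapting the averaging method of Bochner and Montgomery to maps which are controlled only on a large set.

We use the following classical results \cite[Chapters IV and V]{MZ}.
\begin{itemize}
\item (Gleason--Yamabe) Every identity neighborhood in a locally compact group contains a compact subgroup which is normal in an open subgroup, with Lie quotient.
\item (Bochner--Montgomery) A locally compact group acting continuously and effectively by diffeomorphisms of a connected manifold is a Lie group. A continuous action of a Lie group by diffeomorphisms is smooth.
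\end{itemize}

Fix a small closed ball $B$ inside a coordinate chart of $\tM$. For $\gamma$ near the identity, the displacement $D_\gamma(z)=\gamma z-z$ is defined on a neighborhood of $B$.

\begin{lemma}\label{lem:lusin}
Let $\eta>0$. For every $\gamma\in H$ close enough to the identity there is a compact set $B_\gamma\subset B$, with $m(B\setminus B_\gamma)\le\eta$, on which $D_\gamma$ is $\frac14$-Lipschitz.
\end{lemma}

\begin{proof}
We may assume that $\gamma\in\Gamma_\infty$, because both properties pass to Hausdorff limits of the sets $B_\gamma$. Let $K$ be a regular set which covers a neighborhood of $B$ up to measure $\eta/2$, and put $B_\gamma=B\cap K\cap\gamma^{-1}K$.

Fix a small $\delta>0$. For $z\in B_\gamma$, Lemma \ref{lem:control}(1) bounds the $C^2$ norm of $D_\gamma$ on $W^\sigma_\delta(z)$ independently of $z$ and $\gamma$. As $\gamma\to\id$, the $C^0$ norm tends to zero, and by interpolation so does the $C^1$ norm. If $z,z'\in B_\gamma$ are within distance $\delta/C_0$, we compare $D_\gamma(z)$ and $D_\gamma(z')$ through the point $[z,z']$. For more distant pairs the $C^0$ bound suffices.
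\end{proof}

\begin{proposition}\label{prop:lie}
The group $H$ is a Lie group.
\end{proposition}

\begin{proof}
By the Gleason--Yamabe theorem, it is enough to show that every sufficiently small compact subgroup $A\subset H$ is a Lie group. Let $B'$ be the ball concentric with $B$ of half the radius. We may assume that $AB'\subset B$, and that Lemma \ref{lem:lusin} applies to all $c\in A$ with $\eta=m(B')/4000$. The admissible pairs $(c,B_c)$ form a compact set, so we can choose $B_c$ as a Borel function of $c$.

Let $c,c'\in A$ be independent and Haar distributed. Consider the probability that $z\notin B_c$ or $c'z\notin B_c$. Its integral over $z\in B'$ is at most $2\eta$. So it is at most $10^{-3}$ on a set of positive measure. Fix $z$ in this set satisfying Lemma \ref{lem:ae} for $H'=A$, and put $y(c)=cz-z$. With probability at least $1-10^{-3}$,
\begin{equation}\label{eq:add}
|y(cc')-y(c')-y(c)|=|D_c(c'z)-D_c(z)|\le\tfrac14|y(c')| .
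\end{equation}

Let $t$ be the least number such that $|y|\le t$ with probability at least $0.9$. Suppose that $t>0$. Then $|y|\ge t$ with probability at least $0.1$. By Markov's inequality there is $c$ with $|y(c)|\ge t$ for which \eqref{eq:add} fails on a set of $c'$ of measure at most $0.02$. Since $4(0.1)+3(0.02)<1$, we can find $c''\in A$ such that
\begin{itemize}
\item $|y(c^ic'')|\le t$ for $0\le i\le3$, and
\item \eqref{eq:add} holds with $c'=c^ic''$ for $0\le i\le 2$.
\end{itemize}
Adding these three instances of \eqref{eq:add} gives $3t\le 3|y(c)|\le2t+\frac34t$, which is absurd.

Thus $t=0$. The stabilizer of $z$ in $A$ has measure greater than $1/2$, so it is all of $A$. By Lemma \ref{lem:ae}, $A$ acts by diffeomorphisms on $W^s(z)\times W^u(z)$. An element acting trivially there is the identity near $z$, by Lemma \ref{lem:rect}. It is then the identity of $H$, by Proposition \ref{prop:uc} applied to an approximating sequence. So $A$ is a Lie group by the Bochner--Montgomery theorem.
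\end{proof}

\section{Structure of the identity component}\label{sec:nil}

Let $N$ be the identity component of $H$. It is open in $H$ and is normalized by $\Gamma$ and $\tilde\rho$. Put $\Lambda_n=\Gamma_n\cap N$ and $\Lambda=\Lambda_0$. These subgroups are discrete, and their union is dense in $N$.

\subsection{Counting elements near the identity}

\begin{proposition}\label{prop:count}
We have $[\Lambda_1:\Lambda]=d$ and $H=\Gamma N$.
\end{proposition}

\begin{proof}
Choose a regular set $K$ with $\mu(\pi K)>1/2$. By Lemma \ref{lem:control}(2), Proposition \ref{prop:uc} and compactness, there are $\tau>0$ and a finite partition of $K$ into small pieces, each equipped with continuous bases, with the following property. If $\gamma\in\Gamma_\infty$, if $z$ and $\gamma z$ lie in the same piece, and if $\|L(\gamma,z)-\id\|\le\tau$, then $\gamma\in N$.

Fix $\epsilon>0$ and take $M_n$ from Proposition \ref{prop:subexp}. For large $n$ we have $\mu(\pi K\cap M_n)\ge1/2$. Since $\mu$ is balanced, some fiber of $g^n$ contains at least $d^n/2$ points of this set. Lift them to $K$. The lifts have the form $\gamma_iz$, where $z$ is one of them and the elements $\gamma_i\in\Gamma_n$ lie in distinct cosets $\Gamma\gamma_i$.

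Let $D$ be the size of the square matrices $L_i=L(\gamma_i,z)$. We have $\|L_i^{\pm1}\|\ll e^{\epsilon n}$. Sort the indices $i$ according to the piece containing $\gamma_iz$ and the position of $L_i$ in a grid of mesh $ce^{-\epsilon n}$, where $c$ is a small constant. The number of classes is $\ll e^{2D^2\epsilon n}$. If $i$ and $j$ are in the same class, then
$$\|L(\gamma_i\gamma_j^{-1},\gamma_jz)-\id\|=\|(L_i-L_j)L_j^{-1}\|\le\tau,$$
and hence $\gamma_i\gamma_j^{-1}\in\Lambda_n$. Fixing $j$ in a largest class and varying $i$, we obtain
$$[\Lambda_n:\Lambda]\gg d^ne^{-2D^2\epsilon n}.$$

Conjugation by $G$ takes $\Lambda_{i+1}$ to $\Lambda_i$, so $[\Lambda_n:\Lambda]=[\Lambda_1:\Lambda]^n$. Also $[\Lambda_1:\Lambda]\le[\Gamma_1:\Gamma]=d$. Since $\epsilon$ is arbitrary, $[\Lambda_1:\Lambda]=d$. It follows that $\Gamma_n=\Gamma\Lambda_n$ for all $n$. The open subgroup $\Gamma N$ thus contains $\Gamma_\infty$, and so it equals $H$.
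\end{proof}

\subsection{Nilpotency}

\begin{proposition}\label{prop:nil}
The group $N$ is nilpotent and simply connected, and $\Lambda$ is a cocompact lattice in it. The action of $H$ on $\tM$ is proper, and the action of $N$ is free.
\end{proposition}

\begin{proof}
By the theorem of Zassenhaus \cite[Theorem 8.16]{Rag}, $N$ has an identity neighborhood $O$ whose intersection with any discrete subgroup lies in a connected nilpotent subgroup. So iterated commutators of length $\dim N+1$ are trivial on each set $O\cap\Lambda_n$. By density they are trivial on $O$. Since $O$ generates $N$, the group $N$ is nilpotent.

Let $\widetilde N$ be the universal cover of $N$, and let $\widetilde\Lambda_n$ be the preimage of $\Lambda_n$. These discrete groups are commensurable, so they have the same Zariski closure. Their union is dense, so this closure is $\widetilde N$. Therefore $\widetilde\Lambda_0$ is a cocompact lattice \cite[Chapter II]{Rag}, and so is $\Lambda$.

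Conjugation by $G$ lifts to an automorphism $\beta$ of $\widetilde N$ with $\widetilde\Lambda_n=\beta^{-n}\widetilde\Lambda_0$. On the abelianization, $\beta$ is given by an integer matrix. No eigenvalue of this matrix is an algebraic unit. Otherwise $\beta$ would preserve the image of $\widetilde\Lambda_0$ in a nonzero rational quotient, and the dense group $\bigcup\widetilde\Lambda_n$ would have discrete image there.

The eigenvalues of $\beta$ on the Lie algebra are products of these algebraic integers, so none of them is a unit. But $\beta$ restricts to an automorphism of the discrete central subgroup $\ker(\widetilde N\to N)$, where its eigenvalues are units. So this kernel is trivial.

Finally, $\Gamma$ acts properly and is cocompact in $H=\Gamma N$. Hence $H$ acts properly. Since $N$ has no nontrivial compact subgroup, it acts freely.
\end{proof}

\section{Regularity of the nilpotent action}\label{sec:reg}

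Let $\n$ be the Lie algebra of $N$, and form the flat bundle $\mathcal N=\Gamma\backslash(\tM\times\n)$ over $M$ using the adjoint action. Let $\alpha$ be the automorphism of $\n$ induced by conjugation with $F$. Then $(z,v)\mapsto(Fz,\alpha v)$ defines a smooth lift of $f$ to $\mathcal N$. Choose a smooth norm $|v|_z$ on $\mathcal N$. Since $M$ is compact and the action of $N$ is continuous and free, any sequence $(z_j,v_j)$ satisfies
\begin{equation}\label{eq:cont}
|v_j|_{z_j}\to0\quad\Longleftrightarrow\quad\max_{0\le t\le1}\dist(\exp(tv_j)z_j,z_j)\to0 .
\end{equation}

\subsection{Stable and unstable subalgebras}
For $\sigma=s,u$, put
$$\n^\sigma_z=\{v\in\n:\exp(tv)z\in W^\sigma(z)\text{ for all }t\in\R\}.$$
Since $N$ preserves $W^\sigma$, this set is constant along $W^\sigma(z)$, and $\n^\sigma_{hz}=\Ad(h)\n^\sigma_z$ for $h\in N$.

\begin{lemma}\label{lem:split}
The sets $\n^\sigma_z$ are subalgebras which depend continuously on $z$, and $\n=\n^s_z\oplus\n^u_z$.
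\end{lemma}

\begin{proof}
The map $(z,v)\mapsto\pi(\exp(v)z)$ from $\mathcal N$ to $M$ is $f$-equivariant. Suppose that a nonzero vector of $\mathcal N$ had a bounded full orbit. A small multiple of it would give two distinct full orbits of $f$ which stay close, contradicting expansiveness. So the pullback of $\mathcal N$ to $\widehat M$ has no nonzero bounded orbit. A linear cocycle with this property over a chain recurrent homeomorphism is uniformly hyperbolic, by a theorem of Selgrade \cite{Sel}.

Along the orbit $(\pi F^nz)_{n\in\Z}$ we thus get a splitting of $\n$ which is continuous in $z$. Its summands consist of the vectors with $|\alpha^nv|_{F^nz}\to0$ as $n\to+\infty$, and as $n\to-\infty$, respectively. They are subalgebras because the bracket is bounded on $\mathcal N$. By \eqref{eq:cont} they equal $\n^s_z$ and $\n^u_z$.
\end{proof}

\subsection{From almost every leaf to every leaf}
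We use an inequality of Doeblin--Fortet type. Let $(W,T)$ be $(W^s,F)$ or $(W^u,F^{-1})$.

\begin{lemma}\label{lem:DF}
Let $E\to M$ be a smooth vector bundle to which $f$ lifts smoothly by fiberwise isomorphisms, and let $\kappa'\ge0$. For every large $l$ there are $n\ge1$ and $C>0$ such that, for all $z\in\tM$ and all smooth sections $\psi$ of $\pi^*E$ over $W(T^nz)$,
$$\|(T^n)^*\psi\|_{C^l(W_1(z))}\le\tfrac14e^{-\kappa'n}\|\psi\|_{C^l(W_{1/2}(T^nz))}+C\|\psi\|_{C^0(W_{1/2}(T^nz))}.$$
\end{lemma}

\begin{proof}
The derivatives of $\psi$ of order $l$ enter the left side with coefficient at most $C_le^{cn}\lambda^{ln}$. Here $e^c$ bounds the bundle maps and their inverses, and $C_l$ does not depend on $n$. The remaining terms are bounded by $C_{l,n}\|\psi\|_{C^{l-1}}$. Take $l$ with $e^{c+\kappa'}\lambda^l<1$, and then take $n$ large. Finally, use the interpolation inequality $\|\psi\|_{C^{l-1}}\le\epsilon\|\psi\|_{C^l}+C_\epsilon\|\psi\|_{C^0}$.
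\end{proof}

We combine it with the following observation. If $b$ is a $\Gamma$-invariant measurable function on $\tM$ which is finite almost everywhere, then
\begin{equation}\label{eq:rec}
b\le\tfrac12\,b\circ T^n+C\ \text{ a.e.}\quad\Longrightarrow\quad b\le2C\ \text{ a.e.}
\end{equation}
Indeed, the functions $(b-2C)^+$ and $(b-2C)^+\circ f^n$ on $M$ have the same distribution, while one of them is at most half of the other.

\begin{proposition}\label{prop:orbits}
For every $z$ the orbit map $h\mapsto hz$ is smooth on $N$. Its derivatives are bounded locally uniformly in $(h,z)$.
\end{proposition}

\begin{proof}
For almost every $z$ the group $\exp\n^\sigma_z$ acts smoothly on $W^\sigma(z)$, by Lemma \ref{lem:ae} and the Bochner--Montgomery theorem. Let $\xi_v$ be the vector field on this leaf generated by $v\in\n^\sigma_z$. For large $l$ put
$$b(z)=\sup\|\xi_v\|_{C^l(W^\sigma_1(z))},\qquad b_0(z)=\sup\|\xi_v\|_{C^0(W^\sigma_{1/2}(z))},$$
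where the suprema are over $v\in\n^\sigma_z$ with $|v|_z\le1$. We have $\xi_v=(T^n)^*\xi_{v'}$ with $v'=\alpha^{\pm n}v$, and $|v'|_{T^nz}\le e^{\kappa'n}|v|_z$ for some fixed $\kappa'$. Lemma \ref{lem:DF} gives
\begin{equation}\label{eq:b}
b\le\tfrac14\,b\circ T^n+C\,b_0\circ T^n .
\end{equation}

We claim that $b_0\le\epsilon b+C_\epsilon$ for each small $\epsilon>0$. Suppose that $|\xi_v(w)|>\epsilon b(z)$, where $w\in W^\sigma_{1/2}(z)$ and $|v|_z\le1$. On a coordinate ball about $w$ of radius comparable to $\epsilon$, the field $\xi_v$ differs from $\xi_v(w)$ by at most $|\xi_v(w)|/2$. So its flow moves $w$ a distance comparable to $\epsilon$ in time $\ll\epsilon/|\xi_v(w)|$. By \eqref{eq:cont}, this time is bounded below in terms of $\epsilon$. This proves the claim.

By the claim, \eqref{eq:b} and \eqref{eq:rec}, the function $b$ is essentially bounded. So for almost every $z$, the map $v\mapsto\exp(v)z$ has uniformly bounded derivatives of each order on a ball of fixed radius in $\n^\sigma_z$. Since $m$ has full support, the Arzel\`a--Ascoli theorem extends this to every $z$.

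Now $h\exp(v)z=\exp(\Ad(h)v)hz$. Hence the orbit map has locally uniformly bounded derivatives along the left cosets of $\exp\n^s_z$ and along those of $\exp\n^u_z$. By Lemma \ref{lem:split}, these cosets form two smooth transverse foliations of $N$. Choose local coordinates $t_i$ in which both are coordinate foliations. Then all pure derivatives of the orbit map are bounded, and interior estimates for the elliptic operators $\sum_i\partial_{t_i}^{2l}$ bound the mixed derivatives.
\end{proof}

\begin{proposition}\label{prop:smooth}
The action of $N$ on $\tM$ is smooth.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:orbits}, the formula
$$\iota_z(v)=\frac{d}{dt}\Big|_{t=0}\exp(tv)z$$
defines a continuous $f$-invariant section of $\mathrm{Hom}(\mathcal N,TM)$. It suffices to show that $\iota$ is smooth, since $\exp(tv)$ is the flow of $\iota(v)$.

We first prove that $\iota$ is smooth on almost every leaf of $W=W^\sigma$. Let $z$ satisfy Lemma \ref{lem:ae} for $H'=N$. For positive integers $l,R,C$, let $N_{l,R,C}$ be the set of $h\in N$ which are diffeomorphisms on $W(z)$ and whose first $l$ derivatives on $W_R(z)$ are bounded by $C$. Almost every $h\in N$ has the property that, for all $l$ and $R$, it belongs to some $N_{l,R,C}$ and is a density point of that set. Fix such an $h$, along with $l\ge3$, $R$ and the corresponding $C$. Let $D\subset W_R(z)$ be a small disc, and write $\Psi(v,w)=\exp(v)hw$ in a chart, for $w\in D$ and small $v\in\n$.

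Fix a finite subset of $\n$ on which polynomials of degree less than $l$ interpolate uniquely. For small $\delta$ we can perturb it to points $v_i$ with $\exp(\delta v_i)h\in N_{l,R,C}$, by an amount tending to zero with $\delta$. Given $v\in\n$, there are bounded coefficients $c_i$ with $\sum c_ip(v_i)=\partial_vp(0)$ for all these polynomials $p$. Put
$$A_\delta(w)=\delta^{-1}\sum_i c_i\Psi(\delta v_i,w).$$
Taylor's formula, Proposition \ref{prop:orbits} and the choice of the $v_i$ give
$$\sup_{w\in D}|A_\delta(w)-\iota_{hw}(v)|\ll\delta^{l-1},\qquad\|A_\delta\|_{C^l(D)}\ll\delta^{-1}.$$
By interpolation, $\|A_\delta-A_{\delta/2}\|_{C^{l-2}(D)}\ll\delta$. Summing over dyadic $\delta$, we see that $w\mapsto\iota_{hw}(v)$ is $C^{l-2}$ on $D$. Since $l$, $R$ and $D$ are arbitrary and $h$ is a diffeomorphism on $W(z)$, the section $\iota$ is smooth on $W(hz)$. By Fubini's theorem and the invariance of $m$, it is smooth on almost every leaf.

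Now apply Lemma \ref{lem:DF} to the bounded invariant section $\iota$, and apply \eqref{eq:rec} to $b(z)=\|\iota\|_{C^l(W_1(z))}$. We get uniform $C^l$ bounds on almost every leaf, and hence on every leaf. So $\iota$ is uniformly smooth along $W^s$ and along $W^u$. By Journ\'e's theorem \cite{Jou}, a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth.
\end{proof}

\subsection{Proofs of the main results}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
By Propositions \ref{prop:nil} and \ref{prop:smooth}, $N$ acts smoothly, freely and properly, and $\Gamma\cap N$ is a lattice. Let $\Phi$ be a lift of an element of the original action. Conjugation by $\Phi$ maps each $\Gamma_n$ into itself, and $\Phi^q\in\Gamma\tilde\rho(\Z^k)$ normalizes $\Gamma_\infty$. So $\Phi$ normalizes $\Gamma_\infty$, and hence $H$ and $N$. This proves (1).

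The $N$-orbits form a smooth $\Gamma$-invariant foliation. Identify each orbit with $N$ by choosing a base point. The formula $\Phi(hz)=(\Phi h\Phi^{-1})\Phi z$ shows that lifts of the action, including deck transformations, are affine maps between orbits. The stabilizer of an orbit in $\Gamma$ acts on it freely and properly, and contains the cocompact group $\Lambda$. So $\Lambda$ has finite index in the stabilizer, and the orbit projects to an infra-nilmanifold. This proves (2).

The quotient $\tM/N$ is a smooth manifold, on which the discrete group $H/N=\Gamma/\Lambda$ acts properly and cocompactly. Thus $Q=\tM/H$ is a closed orbifold. Each $\Phi$ is a diffeomorphism normalizing $N$ and $H$, so it induces a diffeomorphism of $Q$. The map to any invertible factor is constant on the fibers of all $g^n$. Its lift to $\tM$ is therefore invariant under $\Gamma_\infty$, and by continuity under $H$. This proves (3).

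If $d=1$, then $H=\Gamma$ and $N$ is trivial. If $d>1$, then $N$ is nontrivial by Proposition \ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:irreducible}]
In the theorem $Q$ is a point, since otherwise it would be an invertible factor. In the corollary the leaves have positive dimension, so they have codimension zero. In both cases $M$ is a single leaf, and Theorem \ref{thm:structure}(2) gives the conclusion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
Let $f$ be the Anosov diffeomorphism and $f'$ the exact map. Choose a periodic point $p$ of $f$. A power of $f$ permutes each of the finite sets $(f')^{-n}(p)$, and their union is dense. So the periodic points of $f$ are dense, and $f$ is transitive by the spectral decomposition theorem. Theorem \ref{thm:structure}(b) now applies to the action generated by $f$ and $f'$. The map $f'$ induces a topologically exact homeomorphism of $Q$, so $Q$ is a point.
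\end{proof}

\end{document}
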